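\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\lc}{lc}
\newcommand{\Gg}{\mathfrak{g}}
\newcommand{\Gsl}{\mathfrak{sl}}
\newcommand{\GB}{\mathfrak{B}}
\newcommand{\tB}{\tilde{\mathfrak{B}}}
\newcommand{\tT}{\tilde{T}}
\newcommand{\hPhi}{\hat{\Phi}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BH}{\mathbf{H}}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
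\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\iso}{\xrightarrow{\sim}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}

\begin{document}

\title[Functoriality of Webster's link homology]{Functoriality of Webster's link homology and invariants of $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Webster's conjecture that his homology of links colored by minuscule
representations of a simple Lie algebra is functorial for cobordisms. This holds over any
field and with no scalar ambiguity. We show that the theory extends to skein lasagna
invariants of smooth oriented $4$-manifolds. Our main tool is a Lee deformation, defined by
matrix factorizations over Webster's tensor product algebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Quantum groups give invariants in dimension three, and Crane and Frenkel \cite{CrFr} proposed
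that their categorifications should give invariants in dimension four. Webster \cite{We} has
constructed algebras that categorify tensor products of simple modules, and with them a link
homology for every simple Lie algebra $\Gg$. Ebert and Rouquier \cite{EbRou} have recently obtained one
of his categories for $\Gsl_2$ as a higher tensor product, with that program in view. This
article deals with the four-dimensional part of the program, the action of surfaces.

\smallskip
When the colors are minuscule, Webster attaches a map to a movie of a link cobordism. He uses
isomorphisms for the Reidemeister moves, and units and counits of adjunctions for the critical
points. He conjectures that this makes his homology a functor \cite[Conjecture 8.13]{We}.
We prove this conjecture over any field: the isomorphisms and adjunctions can be chosen so
that isotopic cobordisms induce equal maps (Theorem \ref{th:functorial}). We then show that
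the functor extends to links in $3$-spheres and to invariants of smooth oriented $4$-manifolds
with a link in their boundary, whose value on the $4$-ball is Webster's homology
(Theorem \ref{th:skein}).

Besides type $A$, this covers the vector representations of $\mathfrak{sp}_{2n}$ and
$\mathfrak{so}_{2n}$, all spin and half-spin representations, and the representations of dimension
$27$ and $56$ of $E_6$ and $E_7$. Types $E_8$, $F_4$ and $G_2$ have no minuscule
representation. A restriction on the colors is necessary: the homology of the unknot is
infinite-dimensional for the adjoint representation of $\Gsl_2$ \cite[\S 8]{We}, so it cannot be a
Frobenius algebra.

\smallskip
For Khovanov homology, functoriality up to sign is due to Jacobsson \cite{Ja}, Khovanov \cite{Kh}
and Bar-Natan \cite{BN}, and the signs were fixed in \cite{CMW,Bl,Sa}, among others. In type $A$,
Webster's groups agree with Khovanov--Rozansky homology \cite{MaWe}. The functoriality of the
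latter was proved by Ehrig, Tubbenhauer and Wedrich \cite{ETW}, and Morrison, Walker and Wedrich
\cite{MWW1} deduced invariants of $4$-manifolds. Those two proofs use foams. To our knowledge,
the functoriality of Webster's homology was open in all other types, even up to scalars.

\smallskip
We first prove functoriality up to scalars, by Khovanov's method \cite{Kh}. This requires the
determination of the centers of Webster algebras in non-positive degrees. To remove the scalars, we
follow the idea of \cite{Bl,ETW,Sa} of reading them in a deformation of the kind introduced by
Lee \cite{Lee}. The main point is to construct such a deformation without foams. We use matrix
factorizations of a generic linear combination of the central sums of dots. We show that
standard modules become orthogonal there, so that the deformed categories are semisimple
(Theorem \ref{th:semisimple}).

The extension to $4$-manifolds rests on two more arguments. The invariance under rotation comes
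from the action of quiver Hecke algebras. The sweep-around move comes from separating the
spectral parameters of the red strands, in the spirit of the link splitting deformations of
\cite{BaSe,CaKa}. The results that we take from \cite{We} are recalled in \S\ref{se:conv} and listed
as (W1)--(W5).

\section{Notations}

We fix a field $k$ and a complex simple Lie algebra $\Gg$ of type $A$, $B$, $C$, $D$, $E_6$ or $E_7$,
with simple roots $(\alpha_i)_{i\in I}$.

Modules are finitely generated graded right modules, unless otherwise stated. A complex has a
cohomological degree and an internal degree, and $\Ext(M,N)$ denotes the sum of the spaces of
morphisms of all bidegrees in the derived category. Morphisms may be homogeneous of any
bidegree, so that $\simeq$ means isomorphism up to shift. Parity refers to the cohomological degree.

An element of $\Ext(M,N)$ is \emph{minimal} if it spans the first non-zero component, for the
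lexicographic order on (cohomological degree, internal degree). Two minimal elements are
proportional. Minimality is preserved by composition with isomorphisms and by adjunction.

\smallskip
A \emph{color} is a non-zero minuscule dominant weight $\lambda$. A \emph{letter} $a$ is a color with a
direction, up or down. We put $V_a=V_\lambda$ in the first case and $V_a=V_\lambda^*$ in the second,
and we denote by $\lambda_a$ the highest weight of $V_a$. Reversing the direction gives
$\bar a$. Given a sequence of letters $\ba=(a_1,\ldots,a_n)$, we put
$\bar\ba=(\bar a_n,\ldots,\bar a_1)$. A sequence is \emph{balanced} if each color occurs as often up as
down.

Tangles and cobordisms are oriented and their components are colored. A \emph{tangle diagram} is a
vertical product of elementary ones, each made of one crossing, cup or cap and of vertical
strands. We write $D'D$ for $D'$ on top of $D$, and $\ba\otimes D\otimes\bb$ for $D$ with vertical
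strands added on both sides. Given $D:\ba\to\bb$, we denote by $D^\dagger:\bb\to\ba$ its
reflection in a horizontal plane, with the orientation reversed. All levels of a link diagram are
balanced.

\section{Webster algebras}

\subsection{Convolution}
\label{se:conv}
We follow \cite[\S 4]{We}. A \emph{word} is a shuffle of a sequence $\ba$ (red letters) with a
sequence $(i_1,\ldots,i_m)$ of elements of $I$ (black letters). Its weight is
$\sum\lambda_{a_j}-\sum\alpha_{i_r}$. It is \emph{violating} if it starts with a black letter.

The algebra $\tT^\ba$ is spanned by diagrams of strands joining two words. Red strands do not
cross each other. Black strands may carry dots, and they satisfy the relations of the quiver Hecke
algebra $R=\tT^\emptyset$, defined by homogeneous polynomials $Q_{ij}$. Since the Dynkin diagram is a tree,
all choices of the $Q_{ij}$ differ by a rescaling of generators. A black strand $i$ that crosses a
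red strand $a$ twice is equal to $x^{\langle\lambda_a,\alpha_i^\vee\rangle}$, where $x$ is its dot. We denote by
$e_\bu$ the idempotent of a word $\bu$. The algebra $T^\ba$ is the quotient of $\tT^\ba$ by the idempotents of
violating words. We write $T^\ba_\nu$ for its factor of weight $\nu$, and we omit $\ba$ when
it is clear.

Choose a reduced diagram for each permutation of a word that keeps the red letters in order.
The products of those diagrams with monomials in the dots form a basis of $\tT^\ba$
\cite[Proposition 4.16]{We}. So, induction along concatenation is an exact bifunctor
$(M,N)\mapsto M\circ N$. The space $M\circ N$ is a sum of copies of $Me_\bu\otimes Ne_\bv$, one for each
shuffle of $\bu$ and $\bv$ that keeps the red letters in order. If $M$ and $N$ are $T$-modules, so is $M\circ N$.
The restriction of $M\circ N$ to a concatenation subalgebra has the usual Mackey filtration. Whenever we
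use it, it has at most one non-zero step.

Let $w_i$ be the sum of the dots on the black strands labeled $i$. This element is central, it kills simple modules,
and it acts on $M\circ N$ as $w_i\circ 1+1\circ w_i$.

\begin{rem}
\label{re:eigen}
Consider a finite-dimensional ungraded module over an algebraically closed field, and a
generalized eigenspace for the dots. If two adjacent black strands have eigenvalues $0$ and
$t\neq 0$, the usual intertwiner that exchanges them is invertible, because $Q_{ij}(0,t)\neq 0$ for
$i\neq j$.
\end{rem}

\subsection{Standard modules}
Let $R_i=k[x]$ be the quiver Hecke algebra of one strand labeled $i$. The following results are
in \cite[\S\S 3--5]{We}.

\begin{itemize}
\item[(W1)] The algebra $T^\ba$ is finite-dimensional and its category of modules is a graded
$2$-representation of $\Gg$. The module $F_iM$ is the largest quotient of $M\circ R_i$ that is a
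$T$-module, and $E_iM$ is the part of $M$ whose words end with $i$. Given a letter $a$ and a weight
$\xi$ of $V_a$, the algebra $T^a_\xi$ is a matrix algebra over $k$. We denote by $v_\xi$ its simple
module.

\item[(W2)] The algebra $T^\ba$ is split quasi-hereditary. Its standard modules are the
$\Delta_\mu=v_{\mu_1}\circ\cdots\circ v_{\mu_n}$, where $\mu_j$ is a weight of $V_{a_j}$, and their classes
are the pure tensors of weight vectors. Reflecting diagrams turns a right module $M$ into a
left module $\dot M$, and $M\mapsto\dot M^*$ is a duality that fixes simple modules.
Let $e_0$ be the sum of the idempotents of words whose black letters are to the right of all red letters.
Then $e_0Te_0$ is a quotient of $R$, the projective module $P^0=e_0T$ is self-dual, and every standard module
embeds in a sum of copies of $P^0$.
\end{itemize}

Since $P^0$ is injective, every module with a standard filtration embeds in a sum of copies of
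$P^0$. Such a module has therefore no non-zero submodule killed by $e_0$. Also, $P^0$ is faithful.

The first sequence in the next lemma goes back to Kang and Kashiwara \cite{KaKa}.

\begin{lemma}
\label{le:sequences}
Let $M$ be a $T^\ba$-module and $N$ a $T^\bb$-module. There are natural exact sequences, compatible
with the dot of the new strand,
\begin{gather}
\label{eq:KK}
0\to R_i\circ M\xrightarrow{r_M}M\circ R_i\to F_iM\to 0,\\
\label{eq:Leibniz}
0\to F_iM\circ N\to F_i(M\circ N)\to M\circ F_iN\to 0.
\end{gather}
\end{lemma}

\begin{proof}
Violating words of $M\circ R_i$ come only from the shuffle that moves the new strand to the far left. So the
violating part of $M\circ R_i$ is $R_i\otimes M$, and adjunction gives a map $r_M$ with cokernel $F_iM$. It is a
map between free $k[x]$-modules of the same finite rank with a finite-dimensional cokernel, hence it
is injective. The second sequence is the sequence of cokernels for the factorization
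$r_{M\circ N}=(M\circ r_N)(r_M\circ N)$.
\end{proof}

\begin{lemma}
\label{le:Tor}
A $T$-module $M$ has finite projective dimension over $\tT$, and $M\Lotimes_{\tT}T=M$. In particular,
$\Ext$-groups of $T$-modules can be computed over $\tT$.
\end{lemma}

\begin{proof}
Since $T$ has finite global dimension, we can assume $M=e_\bu T$. It is enough to find a finite
projective resolution $P$ over $\tT$ that has $e_\bu\tT$ in degree $0$ and sums of modules $e_\bv\tT$, with $\bv$
violating, in the other degrees. We use induction on the length of $\bu$. When a red letter $a$ is appended
to $\bu$, we take $P\circ v_{\lambda_a}$. When a black letter $i$ is appended, we take the cone of a lift
$R_i\circ P\to P\circ R_i$ of $r_M$.
\end{proof}

\begin{lemma}
\label{le:inflation}
Let $X$ be a simple $T^\ba$-module killed by all $E_i$. The functor $X\circ-$ is the inflation
$N\mapsto X\otimes N$ along a surjection $T^{\ba\bb}\to\End_k(X)\otimes T^\bb$. This surjection kills all diagrams that have a
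black strand between $\ba$ and $\bb$ at some height. We have
$$\Ext(X\circ N,X\circ N')=\Ext(X,X)\otimes\Ext(N,N').$$
\end{lemma}

\begin{proof}
The words of $X$ end with a red letter and those of $N$ do not start with a black one, so the only shuffle is
the trivial one and $X\circ N=X\otimes N$. The action of $T^{\ba\bb}$ on $X\otimes T^\bb$ commutes with the left action
of $T^\bb$. This gives the morphism of algebras, which is already onto on the concatenation subalgebra.
The last statement follows from adjunction and Lemma \ref{le:Tor}.
\end{proof}

\subsection{Centers}

\begin{prop}
\label{pr:center}
If $T^\ba_\nu\neq 0$, its center vanishes in negative degrees and is $k$ in degree $0$.
\end{prop}

\begin{proof}
We use induction on the length of $\ba$ and, for a given $\ba$, descending induction on the norm of
$\nu$. Rickard complexes are complexes of graded bimodules that induce derived equivalences between
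$T_\nu$ and $T_{s_i\nu}$ \cite{ChRou,Rou}. So we can assume $\nu$ is dominant. We can also assume
$\nu\neq\sum\lambda_{a_j}$, since otherwise $T_\nu=k$.

We start with an estimate of the kind used in \cite{CaLa}. Fix $i$ and let $q^2$ stand for the degree of
its dot. Let $z_\nu$ be the graded dimension of the center of $T_\nu$ and $f_\nu$ that of the endomorphism ring of the functor
$F_i$ from weight $\nu+\alpha_i$ to weight $\nu$. Put $m=\langle\nu,\alpha_i^\vee\rangle+2$. In weight $\nu+\alpha_i$, we have
$E_iF_i\simeq F_iE_i\oplus\id^{\oplus[m]}$, and the units $\id\to E_iF_i$ and $\id\to F_iE_i$ have degrees
$q^{1-m}$ and $q^{1+m}$. Applying $\Hom(\id,-)$, we obtain
$$f_\nu=q^{2m}f_{\nu+\alpha_i}+(1+q^2+\cdots+q^{2m-2})z_{\nu+\alpha_i}.$$
The same formula holds with $\nu$ replaced by $\nu+r\alpha_i$ for $r>0$, and those weights have a larger norm than
$\nu$. So, the endomorphisms of $F_i$ of degree $\le 0$ are scalars.

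Let $z$ be a homogeneous central element of $T_\nu$ of degree $\le 0$. It acts on all modules $F_iM$ by a
scalar $c_i$. By Lemma \ref{le:inflation} and induction, it acts by one and the same scalar on all
$\Delta_\mu$ with $\mu_1=\lambda_{a_1}$. Subtracting that scalar, we assume that it kills them.

Consider now $\mu$ with sum $\nu$ and $\mu_1\neq\lambda_{a_1}$. There is $i$ with
$\langle\mu_1,\alpha_i^\vee\rangle=-1$. Since $\nu$ is dominant, there is $j>1$ with $\langle\mu_j,\alpha_i^\vee\rangle=1$. Let
$\mu'$ be obtained from $\mu$ by adding $\alpha_i$ to the first entry, and $\mu''$ from $\mu'$ by subtracting
$\alpha_i$ from the $j$-th entry. By (\ref{eq:Leibniz}), both $\Delta_\mu$ and $\Delta_{\mu''}$ are subquotients of
$F_i\Delta_{\mu'}$, so $z$ acts on them by the same scalar. By descending induction on $\mu_1$, the element
$z$ kills all standard modules. Hence $c_i=0$ whenever $F_i\neq 0$. So $z$ kills the faithful module
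$e_0T_\nu$, and $z=0$.
\end{proof}

\subsection{Invariant module}
Given a letter $a$, there is a unique simple $T^{a\bar a}_0$-module $L=L_a$ killed by all $E_i$
\cite[\S 7]{We}. Let $\xi_0$ be the lowest weight of $V_a$ and let $h(\xi)$ be the height of $\xi-\xi_0$.

\begin{lemma}
\label{le:L}
Given a weight $\xi$ of $V_a$, the space $\Ext(\Delta_{\xi,-\xi},L)$ is a line in cohomological degree
$h(\xi)$. The module $L$ is an iterated extension of the objects $\Delta_{\xi,-\xi}[h(\xi)]$, each taken once. The
space $\Ext(L,L)$ is even and has dimension $\dim V_a$.
\end{lemma}

\begin{proof}
If $\xi\neq\xi_0$, there is $i$ such that $\xi'=\xi-\alpha_i$ is a weight, and (\ref{eq:Leibniz}) gives an exact sequence
$$0\to\Delta_{\xi',-\xi'}\to F_i\Delta_{\xi,-\xi'}\to\Delta_{\xi,-\xi}\to 0.$$
Since $\Ext(F_i-,L)=0$, the space $\Ext(\Delta_{\xi,-\xi},L)$ is $\Ext(\Delta_{\xi_0,-\xi_0},L)$ with degrees raised by
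$h(\xi)$. These spaces are not all zero, and $\Delta_{\xi_0,-\xi_0}$ is an indecomposable projective module. This gives the first statement. By
duality, it computes the $\Ext$-groups from $L$ to costandard modules, which gives the second
statement. The third follows, because $\Ext(\Delta_{\xi,-\xi}[h(\xi)],L)$ is a line in degree $2h(\xi)$.
\end{proof}

\subsection{Tangle functors}
Webster attaches to a tangle diagram $D:\ba\to\bb$ a functor $\Phi(D):D^b(T^\ba)\to D^b(T^\bb)$, given by a
complex of bimodules. It preserves weights and is the composition of the functors of the elementary
diagrams. When $\ba$ is empty, we identify $\Phi(D)$ with its value on $k$. The homology $\CK(D)$ of a link
diagram is the cohomology of $\Phi(D)$. The following results are in \cite[\S\S 6--8]{We}.

\begin{itemize}
\item[(W3)] Let $\tB$ be the bimodule spanned by diagrams with one crossing of two given
consecutive red strands, through which black strands slide freely. It has bases as in \S\ref{se:conv}, for any
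choice of reduced diagrams. Its quotient $\GB$ by violating diagrams has a standard filtration as a left
and as a right module. The functor $-\Lotimes\GB$ is an equivalence that commutes with the $E_i$ and induces
the flip of two tensor factors on ungraded Grothendieck groups. This functor and its inverse are attached to
the two kinds of crossings.

\item[(W4)] The functor of a cup inserts $L$. It sends $e_{\bu\bv}T$, where the cup falls between $\bu$ and
$\bv$, to the largest quotient of $e_\bu T\circ L\circ e_\bv\tT$ that is a $T$-module. For a cup at the far right, this is
the functor $-\circ L$. For a cup at the far left, it is $L\circ-$, as $F_iL=0$. The bimodule of a cap is the reflection
of that of the corresponding cup.

\item[(W5)] Up to isomorphism, $\Phi(D)$ depends only on the framed tangle. A change of framing
acts by a shift that depends only on the color. On each $D^b(T^\ba_\nu)$, a full twist of all strands gives a
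Serre functor, up to shift.
\end{itemize}

\begin{lemma}
\label{le:local}
Let $D$ be a tangle diagram without caps. There are natural isomorphisms
$$\Phi(D\otimes\bb)(M\circ N)\simeq\Phi(D)(M)\circ N\quad\text{and}\quad
\Phi(\ba\otimes D)(M\circ N)\simeq M\circ\Phi(D)(N).$$
\end{lemma}

\begin{proof}
Up to isotopy, $D$ is a product of crossings and of cups at the far left. It is also a product of crossings and of
cups at the far right. By (W4), it is enough to treat the crossing given by $\GB$.

If a basis diagram of $\tB$ ends at a violating word, we can choose it so that the violating strand goes
to the far left before the red crossing. So $M\otimes_{\tT}\tB$ is a $T$-module, equal to $M\otimes_T\GB$,
for every $T$-module $M$. A permutation of a concatenation of two words factors uniquely into
permutations of the two words followed by a shuffle. So, concatenation of diagrams gives isomorphisms
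$(M\otimes\tB)\circ N\iso(M\circ N)\otimes\tB$ and $M\circ(N\otimes\tB)\iso(M\circ N)\otimes\tB$, first for projective
$\tT$-modules and then for all modules. Finally, if $M$ and $N$ are projective $T$-modules, then $M\circ N$ has a
standard filtration, hence it has no higher Tor with $\GB$.
\end{proof}

\section{Mixed bimodules}

\subsection{Definition}
\label{se:mixed}
Let $A$ and $B$ be two of the algebras $T^\ba_0$. A \emph{mixed bimodule} is a bounded complex $X$ of
$(A,B)$-bimodules with bimodule endomorphisms $\epsilon_i$ of bidegree $(-1,\deg w_i)$, for $i\in I$, such that
$$\epsilon_i^2=0,\quad\epsilon_i\epsilon_j=-\epsilon_j\epsilon_i\quad\text{and}\quad
(d\epsilon_i+\epsilon_id)(m)=mw_i-w_im.$$
When $A=k$, we speak of a \emph{mixed module}. Mixed bimodules are dg modules over a Koszul algebra that lies in
non-positive cohomological degrees, and we view them in its derived category. That category has a standard
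$t$-structure. The heart consists of the bimodules on which the two actions of each $w_i$ agree, with
$\epsilon_i=0$. We will use this in the following form.

\begin{itemize}
\item[($*$)] A mixed bimodule with cohomology in a single degree is determined by that cohomology. It has no
negative self-extensions, and its endomorphisms of cohomological degree $0$ are those of the bimodule.
\end{itemize}

Our algebras have finite global dimension. By truncating a semi-free resolution, we can therefore replace a mixed
bimodule by one whose terms are projective on both sides. For such models, $X\otimes_BY$ is a mixed
bimodule for the operators $\epsilon_i\otimes 1+1\otimes\epsilon_i$. The duals $\Hom_B(X,B)$ and $\Hom_A(X,A)$ are
mixed bimodules for the transposed operators, and the evaluation and coevaluation maps commute
with the $\epsilon_i$. So mixed bimodules form a bicategory with left and right adjoints. Forgetting the
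$\epsilon_i$ commutes with products and adjoints, and it detects isomorphisms.

\subsection{Lifting tangle functors}
We consider tangle diagrams between balanced sequences and we work in weight $0$. We lift $\Phi(D)$ to a
mixed bimodule $\hPhi(D)$. The shifts will be fixed in \S\ref{se:normal}.

The bimodule $\GB$ is in the heart, as dots slide through red strands. It is invertible as a mixed bimodule,
since the unit and counit of its adjunction are isomorphisms. This defines $\hPhi$ on crossings. By (W4) and Lemma
\ref{le:inflation}, a cup and a cap at the far left are given by the bimodules $L\otimes T$ and
$\dot L\otimes T\simeq L^*\otimes T$, which are in the heart. Any other cup $t$ is isotopic to $\beta t_0$, where $\beta$ is a
braid and $t_0$ is a cup at the far left. We choose $\beta$ and we put $\hPhi(t)=\hPhi(\beta t_0)$ and
$\hPhi(t^\dagger)=\hPhi(t_0^\dagger\beta^{-1})$. By (W5), $\hPhi(D)$ lifts $\Phi(D)$.

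\smallskip
We say that a tangle diagram is \emph{simple} if it is isotopic to one in which all caps lie below all cups.

\begin{prop}
\label{pr:rigid}
Let $D$ and $D'$ be isotopic simple diagrams. There is an isomorphism $\hPhi(D)\iso\hPhi(D')$, and every
such isomorphism is minimal.
\end{prop}

\begin{proof}
Composing with braids, we can assume that $D$ is isotopic to a product of caps at the far left followed by cups
at the far left. Let $\bc$ be the sequence of the remaining strands. It is balanced, so $T^\bc_0\neq 0$. By (W5) and
Lemma \ref{le:inflation}, both $\hPhi(D)$ and $\hPhi(D')$ have cohomology in a single degree, isomorphic to
$X^*\otimes T^\bc_0\otimes Y$, where $X$ and $Y$ are tensor products of modules $L_a$. This bimodule is inflated from a Morita
equivalence between $\End_k(X)\otimes T_0^\bc$ and $\End_k(Y)\otimes T_0^\bc$, so its endomorphism ring is the center of
$T^\bc_0$. We conclude by ($*$) and Proposition \ref{pr:center}.
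\end{proof}

\begin{prop}
\label{pr:adjoint}
Up to shifts, $\hPhi(D^\dagger)$ is left and right adjoint to $\hPhi(D)$.
\end{prop}

\begin{proof}
It is enough to treat a cup $t$ at the far left. The left adjoint of $L\otimes T$ is $L^*\otimes T$. As a functor,
the right adjoint is therefore $S\,\Phi(t^\dagger)\,S'^{-1}$, where $S$ and $S'$ are the Serre functors. A full twist slides
through a cap up to framing, so this functor is isomorphic to $\Phi(t^\dagger)$ by (W5). By ($*$), the mixed right
adjoint is isomorphic to $\hPhi(t^\dagger)$.
\end{proof}

\section{Lee deformation}

\subsection{Matrix factorizations}
Let $\BF=k(u_i)_{i\in I}$ be a field of rational functions. We put $w=\sum u_iw_i$ and
$\theta=\sum u_i\epsilon_i$. Given a mixed module $P$ with projective terms, $(P\otimes\BF,d+\theta)$ is a matrix
factorization of $w$ in the sense of \cite{Ei}.

Let $\CS^\ba$ be the $\BZ/2$-graded category whose objects are the mixed $T^\ba_0$-modules with projective terms,
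and where $\Hom_\CS(P,P')$ is the cohomology of $\Hom_T(P,P')\otimes\BF$ for the supercommutator with $d+\theta$.
The complex is bounded, so there is a finite spectral sequence from $\Ext_T(P,P')\otimes\BF$ to
$\Hom_\CS(P,P')$. In particular, these two spaces have the same Euler characteristic, and quasi-isomorphisms
become invertible in $\CS^\ba$. So every mixed module defines an object of $\CS^\ba$, and distinguished triangles give
long exact sequences. Mixed bimodules induce functors between the categories $\CS^\ba$, and their morphisms induce
natural transformations, compatibly with compositions.

We also need a version over $\tT$. Let $P$ be a mixed $\tT$-module with projective terms and let $Y$ be an
ungraded $(\tT\otimes\BF)$-module killed by $w$. We denote by $\BH(P,Y)$ the cohomology of $\Hom_{\tT}(P,Y)$ for the
composition with $d+\theta$. We leave extensions of scalars to $\BF$ implicit. Short exact sequences in $Y$ give long
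exact sequences.

\begin{lemma}
\label{le:regular}
If $w$ acts injectively on a $(\tT\otimes\BF)$-module $X$, then $\BH(P,X/wX)=0$.
\end{lemma}

\begin{proof}
The operator $\delta$ on $\Hom_{\tT}(P,X)$ given by $d+\theta$ satisfies $\delta^2=w$, so it is injective. If
$\delta f=wg$, then $f=\delta g$.
\end{proof}

\subsection{Cuspidal modules}
Fix a convex order $\prec$ on the positive roots. We recall some results of \cite{McN} and
\cite[\S\S 2--3]{BKM}, valid over any field. For each positive root $\beta$, there is a simple $R$-module
$S_\beta$, whose words have content $\beta$, with the following properties.

\begin{itemize}
\item If a word of $S_\beta$ is cut into two non-empty parts, the content of one part is a sum of roots
$\prec\beta$ and that of the other is a sum of roots $\succ\beta$. Which of the two comes first does not depend on the word or
on the cut. No non-zero element is a sum of both kinds.
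\item The simple $R$-modules are the heads of the ordered products $S_{\beta_1}\circ\cdots\circ S_{\beta_r}$, and the
decomposition matrix of those products is unitriangular.
\item There is an $R$-module $\hat S_\beta$ with endomorphism ring $k[z]$, where $\deg z=(\beta,\beta)$. It is free over
$k[z]$ and $\hat S_\beta/z\hat S_\beta=S_\beta$.
\end{itemize}

\begin{lemma}
\label{le:linear}
The element $w$ acts on $\hat S_\beta$ by a polynomial in $z$ that has a simple zero at $0$.
\end{lemma}

\begin{proof}
There is a simple root $\alpha_i$ that has the same length as $\beta$ and has coefficient $1$ in $\beta$. In types $B$ and $C$,
this is seen on the list of roots. In the other types, the support of $\beta$ has type $A$, $D$, $E_6$ or $E_7$,
and the highest root of the support has a coefficient equal to $1$. For degree reasons, $w_i$ acts by
$cz$ for some $c\in k$. It is enough to show that $c\neq 0$.

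Consider $\hat S_\beta/(z-1)$, over an algebraic closure of $k$. It has the same words as $S_\beta$. The center of $R$ acts
on it by scalars, so all generalized eigenspaces for the dots have the same multiset of pairs (label,
eigenvalue). The module $\hat S_\beta$ is infinite-dimensional and finitely generated over the center. So some
central element of positive degree acts on it by a non-zero monomial in $z$, and the eigenvalues are not all zero.

Assume $c=0$. Then the strand labeled $i$ has eigenvalue $0$. Let $\gamma$ be the content of the set of strands with
eigenvalue $0$. We have $\gamma\neq 0,\beta$. By Remark \ref{re:eigen}, those strands can be moved all to the
left, and also all to the right. So $\gamma$ is a sum of roots $\prec\beta$ and a sum of roots $\succ\beta$, a contradiction.
\end{proof}

\begin{lemma}
\label{le:vanishing}
Let $S$ be a finite-dimensional $R$-module of non-zero weight and $N$ a $T$-module, both killed by the $w_i$.
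Then $\BH(P,S\circ N)=0$ for all $P$.
\end{lemma}

\begin{proof}
By the long exact sequences and unitriangularity, we can assume that $S=S_\beta\circ S'$, where $S'$ is killed by the
$w_i$. Let $X=\hat S_\beta\circ S'\circ N$. This module is free over $\BF[z]$. By Lemma \ref{le:linear}, $w$ acts injectively on $X$,
and $S\circ N=X/zX$ is a direct summand of $X/wX$. We conclude by Lemma \ref{le:regular}.
\end{proof}

\subsection{Semisimplicity}

\begin{thm}
\label{th:semisimple}
We have $\Hom_\CS(\Delta_\mu,\Delta_{\mu'})=0$ for $\mu\neq\mu'$, and $\Hom_\CS(\Delta_\mu,\Delta_\mu)=\BF$. For every object
$M$ of $\CS^\ba$, the canonical map
$$\bigoplus_\mu\Hom_\CS(\Delta_\mu,M)\otimes\Delta_\mu\to M$$
is an isomorphism.
\end{thm}

\begin{proof}
By Lemma \ref{le:Tor}, each $v_\xi$ has a bounded mixed resolution $P_\xi$ by projective $\tT$-modules. Put
$P_\mu=P_{\mu_1}\circ\cdots\circ P_{\mu_n}$. By the same lemma, $P_\mu\otimes_{\tT}T$ is a mixed projective resolution of
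$\Delta_\mu$, hence $\Hom_\CS(\Delta_\mu,\Delta_{\mu'})=\BH(P_\mu,\Delta_{\mu'})$. We compute the latter space by induction on $n$,
for all $\ba$ and all $\mu,\mu'$ with the same sum.

Write $\ba=a\bb$, $\mu=(\xi,\pi)$ and $\mu'=(\xi',\pi')$. The algebra $T^a_\xi$ is a matrix algebra, so the restriction of $v_{\xi'}$ to
$\tT^a_\xi\otimes R$ has the form $v_\xi\otimes S$. Here $S$ is a finite-dimensional $R$-module of weight $\xi'-\xi$,
possibly zero, and it is killed by the $w_i$. The words of $\Delta_{\pi'}$ do not start with a black letter, so the restriction of
$\Delta_{\mu'}$ to $\tT^a_\xi\otimes\tT^\bb$ is $v_\xi\otimes(S\circ\Delta_{\pi'})$. Adjunction gives an isomorphism
$$\Hom(P_\mu,\Delta_{\mu'})=\Hom(P_\xi,v_\xi)\otimes\Hom(P_\pi,S\circ\Delta_{\pi'}),$$
compatible with $d$ and the $\epsilon_i$. The first factor is quasi-isomorphic to $k$ by Lemma \ref{le:Tor}. So
$\BH(P_\mu,\Delta_{\mu'})=\BH(P_\pi,S\circ\Delta_{\pi'})$. This vanishes if $\xi\neq\xi'$, by Lemma \ref{le:vanishing}. If
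$\xi=\xi'$, then $S=k$ and the induction applies.

The canonical map of the theorem now induces an isomorphism on $\Hom_\CS(\Delta_{\mu'},-)$ for all $\mu'$. The standard
modules generate the derived category of mixed modules, since they generate the simple modules. So
the map induces an isomorphism on $\Hom_\CS(M',-)$ for all $M'$.
\end{proof}

\subsection{States}
A \emph{state} of a tangle diagram or of a cobordism assigns to each component of color $\lambda$ a weight $\xi$ of
$V_\lambda$. At each level of a diagram it defines a tuple $\mu$, with entry $\xi$ where the component goes up and $-\xi$ where it
goes down. We consider only states for which these tuples have sum $0$, which is automatic for links. The
\emph{distinguished state} assigns $\lambda$ to each component of color $\lambda$.

\begin{prop}
\label{pr:states}
Let $t$ be an elementary diagram. The space $\Hom_\CS(\Delta_{\mu'},\hPhi(t)\Delta_\mu)$ is a line if $t$ has a state
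with bottom $\mu$ and top $\mu'$, and it vanishes otherwise.
\end{prop}

\begin{proof}
A crossing acts by an equivalence, so it sends $\Delta_\mu$ to some $\Delta_{\mu'}$, up to parity. Euler characteristics and
(W3) show that $\mu'$ is obtained from $\mu$ by exchanging the two entries.

By Lemma \ref{le:L} and Theorem \ref{th:semisimple}, we have $L\simeq\bigoplus_\xi\Delta_{\xi,-\xi}[h(\xi)]$ in
$\CS^{a\bar a}$. We apply the functor $-\circ\Delta_\mu$, which is given by a bimodule in the heart. This settles the
case of a cup at the far left, hence of all cups. The case of caps follows by adjunction.
\end{proof}

As a consequence, composition gives for every $D$ a decomposition
\begin{equation}
\label{eq:statesum}
\Hom_\CS(\Delta_{\mu'},\hPhi(D)\Delta_\mu)=\bigoplus_\sigma\ell(D,\sigma).
\end{equation}
Here $\sigma$ runs over the states of $D$ with bottom $\mu$ and top $\mu'$, and $\ell(D,\sigma)$ is the tensor product of the lines of the
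elementary factors of $D$.

\section{Functoriality}

\subsection{Movies}
We use the theorem of Carter, Rieger and Saito \cite{CRS}, see also \cite{BaLa,Kh}. A link cobordism in
$\BR^3\times[0,1]$ is presented by a \emph{movie}, a sequence of link diagrams in which each step
replaces a few consecutive elementary factors. There are two kinds of steps.

\begin{itemize}
\item Isotopy steps: the Reidemeister moves, the creation or removal of a zigzag, the passage of a crossing
through a cup or a cap, and the exchange of heights of two distant elementary diagrams.
\item Critical points: for a cup $t$, the birth or death of a circle $t^\dagger t$, and the two saddles between
$tt^\dagger$ and the identity diagram.
\end{itemize}

Two movies present cobordisms that are isotopic relative to the boundary if and only if they are related by
local movie moves. Apart from the exchange in time of two steps that affect disjoint sets of factors, the
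moves fall into three families.

\begin{itemize}
\item[(a)] Moves without critical points. Both sides are isotopies between two simple diagrams.
\item[(b)] The cancellation of a birth or a death with a saddle. One side is constant, and the other is
$t\to tt^\dagger t\to t$, where $t$ is a cup or a cap.
\item[(c)] Moves with one critical point on each side. The critical point passes a branch point, a double
arc or a cusp, or it changes height with respect to a distant elementary diagram. At the critical moment, the other
factors in the local diagram are either all crossings, or reduced to one cup or cap that is distant or forms a zigzag.
\end{itemize}

To an isotopy step we attach an isomorphism given by Proposition \ref{pr:rigid}. To a critical point we attach
the unit or counit of one of the adjunctions of Proposition \ref{pr:adjoint}. These choices may depend on the vertical strands on both
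sides of the step. They are extended by the identity on the factors above and below.

\subsection{Normalization}
\label{se:normal}
We fix the shift of $\hPhi(t)$, for each elementary diagram $t$, so that the line of its distinguished state is
even. We leave $\GB$ unshifted, as (W3) allows. We choose a basis vector $b(t)$ of that line. By tensor product, we obtain a
basis vector $b(D)$ of the line of the distinguished state in (\ref{eq:statesum}). Given a movie $m$ from $D$ to $D'$, let
$\hPhi(m)$ be the composition of the morphisms of its steps. Let $c(m)\in\BF$ be the coefficient of $b(D')$ in
the image of $b(D)$.

\begin{lemma}
\label{le:coefficients}
Let $m$ be a step from $D$ to $D'$. The component $\ell(D,\sigma)\to\ell(D',\sigma')$ of $\hPhi(m)$ is non-zero if and only if
$\sigma$ and $\sigma'$ extend to a state of the cobordism. The morphism $\hPhi(m)$ is even.

If $m$ is a movie with steps $m_1,\ldots,m_r$ whose surface has no closed component, then
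$c(m)=c(m_1)\cdots c(m_r)\neq 0$.
\end{lemma}

\begin{proof}
A step acts as the identity on the lines of the factors that it does not affect, so we discard those factors. The step preserves
the bottom $\mu$ and the top $\mu'$. For an isotopy step, a state is determined by $(\mu,\mu')$ and the map is an
isomorphism. Consider now a pair of adjoint functors between categories $\CS^\ba$. By Theorem
\ref{th:semisimple}, they are given by transposed matrices of dual vector spaces. The unit and counit are the sums of
the coevaluation and evaluation maps of the entries, which are non-zero on every non-zero entry. This
proves the first statement for critical points. In particular, $c(m)\neq 0$, and $\hPhi(m)$ is even since
$b(D)$ and $b(D')$ are even.

For a movie, $c(m)$ is thus a sum over the states of the surface that are distinguished on the boundary. If there is
no closed component, there is only one such state.
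\end{proof}

Since all the morphisms are even, steps that affect disjoint sets of factors commute.

\begin{lemma}
\label{le:projective}
If $m$ and $m'$ are the two sides of a local movie move, then $\hPhi(m)=\alpha\hPhi(m')$ for some $\alpha\in k^\times$.
\end{lemma}

\begin{proof}
In case (a), both sides are minimal by Proposition \ref{pr:rigid}. Case (b) is a triangle identity of an
adjunction. In case (c), it is enough to show that the morphism at the critical moment is minimal, since the
other steps are isomorphisms. Crossings are invertible and can be discarded. The morphism then
corresponds by adjunction to the identity of $\hPhi(D)$, where $D$ is a product of at most two cups or caps and has no
closed component. Such a diagram is simple, so this identity is minimal by Proposition \ref{pr:rigid}.
\end{proof}

Let $\lc:\BF^\times\to k^\times$ be the leading coefficient for a monomial order. It is a group
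morphism that restricts to the identity on $k^\times$. We divide the morphism attached to each step $m$ by
$\lc(c(m))$, so that from now on $\lc(c(m))=1$. The two previous lemmas remain true.

\begin{thm}
\label{th:functorial}
The morphism $\hPhi(m)$ depends only on the isotopy class, relative to the boundary, of the cobordism presented
by $m$. In particular, Webster's homology $\CK$ is a functor from links in $\BR^3$ with minuscule colors and
their cobordisms to bigraded vector spaces and homogeneous maps.
\end{thm}

\begin{proof}
Let $m$ and $m'$ be the two sides of a local movie move, and let $\alpha$ be as in Lemma \ref{le:projective}. We have
$c(m)=\alpha c(m')$. The surfaces have no closed component, so $\lc(c(m))=\lc(c(m'))=1$ by Lemma
\ref{le:coefficients}. It follows that $\alpha=1$.
\end{proof}

The moves (b) hold after the normalization. So the morphisms attached to critical points are still units and
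counits of adjunctions, as in Webster's prescription.

\smallskip
Given a link diagram $D$, let $\CK_{\mathrm{Lee}}(D)$ be the cohomology of $(\hPhi(D)\otimes\BF,d+\theta)$. The
decomposition (\ref{eq:statesum}) and Lemma \ref{le:coefficients} give the analog of Lee's theorem.

\begin{cor}
The space $\CK_{\mathrm{Lee}}$ is functorial for cobordisms and is the limit of a spectral sequence starting at
$\CK\otimes\BF$. It is a direct sum of lines indexed by the states of the link. A connected cobordism between two knots
induces an isomorphism on $\CK_{\mathrm{Lee}}$.
\end{cor}

\begin{rem}
The shifts chosen above only serve to fix parities. Let us regrade $\CK(D)$ as in \cite{We}, and then by multiples of the writhes
of the monochromatic sublinks so as to cancel the dependence on framings. Isotopies then have bidegree
$0$. Adding a circle to an identity diagram tensors its functor with the homology of the unknot. By
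minimality, the bidegree $\delta_\lambda$ of a birth and the bidegree $\delta'_\lambda$ of a death depend only on the color
$\lambda$. By the moves (b), the two saddles have bidegrees $-\delta_\lambda$ and $-\delta'_\lambda$. The move (c) at a cusp exchanges the two
saddles, so $\delta_\lambda=\delta'_\lambda$. Thus a cobordism $\Sigma$ has bidegree $\sum_\lambda\chi(\Sigma_\lambda)\delta_\lambda$, where
$\Sigma_\lambda$ is its part of color $\lambda$.
\end{rem}

\section{Extension to $4$-manifolds}

\subsection{Plats}
We will show that certain isotopies act by scalars, and then use the following lemma. It applies in particular to the automorphism
given by an isotopy from $D$ to itself.

\begin{lemma}
\label{le:scalar}
Let $D$ be a link diagram and $g$ an automorphism of $\hPhi(D)$ that sends $b(D)$ to $c\,b(D)$, with $\lc(c)=1$. If $g$
acts on $\CK(D)$ by a scalar $\alpha$, then $\alpha=1$.
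\end{lemma}

\begin{proof}
The endomorphism $g-\alpha$ of a bounded object is zero on cohomology, hence it is nilpotent. So it is nilpotent on
$\CK_{\mathrm{Lee}}(D)$. It follows that $c=\alpha$ and $\alpha=\lc(c)=1$.
\end{proof}

A \emph{half-plat} is a tangle diagram $D:\emptyset\to\ba$ without caps. The object $M=\Phi(D)$ is the image of a convolution
product of modules $L_a$ by an equivalence. By Lemmas \ref{le:inflation} and \ref{le:L}, $\Ext(M,M)$ is even, it vanishes in negative
cohomological degrees, and it is $k$ in cohomological degree $0$. All minimal elements in this section lie in
spaces isomorphic to such an $\Ext(M,M)$, so they are characterized by their cohomological degree.

Every link has a diagram $D_0^\dagger D_1$, where $D_0$ and $D_1$ are half-plats. We put $M_j=\Phi(D_j)$. Let
$[1]\in\CK(D_0^\dagger D_0)$ be the unit of adjunction, a minimal even element. We have an isomorphism
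$$\Ext(M_0,M_1)\iso\CK(D_0^\dagger D_1),\ f\mapsto[f]=\Phi(D_0^\dagger)(f)[1].$$

Given half-plats $D:\emptyset\to\ba$ and $D':\emptyset\to\bb$, with objects $M$ and $M'$, we use Lemma \ref{le:local} to
identify $\Phi(D\otimes\bb)$ with $M\circ-$ and $\Phi(\ba\otimes D')$ with $-\circ M'$. The isotopy that exchanges the heights of $D$
and $D'$ then acts on $M\circ M'$ by a scalar. These isomorphisms of functors are even, and so is the one of
Proposition \ref{pr:cyclic} in weight $0$, because both sides have Euler characteristic $1$ on distinguished states. So they
introduce no signs.

We write $\doteq$ for equality up to a non-zero scalar that does not depend on the classes $f$ and $g$ involved.

\subsection{Disjoint unions}
Stacking link diagrams gives an isomorphism $\CK(\Lambda)\otimes\CK(\Lambda')\iso\CK(\Lambda'\Lambda)$. It is associative and
compatible with cobordisms.

\begin{prop}
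\label{pr:flip}
The isotopy from $\Lambda'\Lambda$ to $\Lambda\Lambda'$ that moves $\Lambda'$ down on the right of $\Lambda$ induces the flip
of the two factors, with the Koszul sign.
\end{prop}

\begin{proof}
Write $\Lambda=D_0^\dagger D_1$ and $\Lambda'=D_0'^\dagger D'_1$, with middle levels $\ba$ and $\bb$. Put
$G=\Phi(D_0^\dagger\otimes\bb)$ and $Z=\Phi(D_0'^\dagger)G$. The first half of the isotopy puts the two links side by side, by
sliding $D'_1$ below $D_0^\dagger$. It comes from an isomorphism of functors
$\vartheta:\Phi(D'_1D_0^\dagger)\iso G(-\circ M'_1)$. So it sends $[f]\otimes[g]$ to the image under $Z(f\circ 1)$ of
$\vartheta([1]\otimes[g])$.

The morphism $\vartheta_{M_0}([1]\otimes-):M'_1\to G(M_0\circ M'_1)$ is minimal. It is therefore proportional to the value at
$M'_1$ of the unit of the adjoint pair $(M_0\circ-,G)$. That unit commutes with $g$. We deduce that the image of
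$[f]\otimes[g]$ is $\doteq Z\bigl((f\circ 1)(1\circ g)\bigr)\zeta$, where $\zeta$ is a minimal element of the cohomology of
$Z(M_0\circ M'_0)$.

In the same way, the inverse of the second half of the isotopy sends $[g]\otimes[f]$ to
$\doteq Z\bigl((1\circ g)(f\circ 1)\bigr)\zeta$. So the isotopy induces a scalar multiple of the flip. The flip is a
morphism of mixed complexes that sends $b(\Lambda'\Lambda)$ to $b(\Lambda\Lambda')$, so the scalar is $1$ by Lemma
\ref{le:scalar}.
\end{proof}

\subsection{Rotation}
Let $U_\ba:\emptyset\to\ba\bar\ba$ be the diagram made of nested cups. We put $C=\Phi(U_\ba^\dagger)$ and
$C'=\Phi(U_{\bar\ba}^\dagger)$. We forget internal degrees in this subsection.

\begin{prop}
\label{pr:cyclic}
For every weight $\nu$, there is an isomorphism $C(M\circ N)\simeq C'(N\circ M)$ of bifunctors on
$D^b(T^\ba_\nu)\times D^b(T^{\bar\ba}_{-\nu})$.
\end{prop}

\begin{proof}
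Put $\bar\mu=(-\mu_n,\ldots,-\mu_1)$. By Lemmas \ref{le:L} and \ref{le:local}, $\Phi(U_\ba)$ is, up to shift, an iterated
extension of the objects $\Delta_\mu\circ\Delta_{\bar\mu}[\sum h(\mu_j)]$. By (W4), $C$ is the derived tensor product with the
reflection of $\Phi(U_\ba)$. Recall that $\Delta_\pi\Lotimes_T\dot\Delta_{\pi'}$ is $k$ if $\pi=\pi'$ and $0$ otherwise. Since
$\sum h(\mu_j)$ depends only on $\sum\mu_j$, the complexes $C(\Delta_\mu\circ\Delta_{\mu'})$ have cohomology in a single degree,
which depends only on $\nu$.

Let $M$ and $N$ have standard filtrations. Then $C(M\circ N)$ has a single cohomology group $H(M,N)$, which is exact
in $M$ and $N$. The left module $G(M)=H(M,T^{\bar\ba})$ has no higher Tor with standard modules, so it has a standard
filtration. We define $H'(M,N)$ and $G'(M)$ in the same way from $C'(N\circ M)$. We have to show that $G$ and $G'$ are
isomorphic on projective modules. We will first do it for $P^0$.

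\smallskip
Put $F=\bigoplus_iF_i$ and let $\tau$ be the crossing of $F^2$. The object $\Phi(U_\ba)$ is the image of a product of modules
$L_a$ by a braid, so it is killed by the $E_i$. Hence $CF=0$, and (\ref{eq:Leibniz}) gives a natural connecting isomorphism
$$\partial:H(M,FN)\iso H(FM,N)$$
that commutes with the dot. We claim that
\begin{equation}
\label{eq:tau}
\partial^2\tau=-\tau\partial^2:H(M,F^2N)\to H(F^2M,N).
\end{equation}

Let $X=F^2(M\circ N)$. The sequences (\ref{eq:Leibniz}) give a filtration $X_2\subset X'\subset X_1\subset X$, where
$X'=F(FM\circ N)$, with
$$X_2=F^2M\circ N,\quad X'/X_2=FM\circ FN,\quad X_1/X'=FM\circ FN,\quad X/X_1=M\circ F^2N.$$
The submodule $X_r$ is generated by the vectors whose words have at least $r$ more black letters to the left of
$\bar\ba$ than the words of $M$. So it is stable under $\tau$. The action induced on $X/X_1$ is that of $\tau$ on
$F^2N$. The action induced on $X_2$ is that of $\tau$ on $F^2M$: when $\tau$ slides across the strands of $N$, the
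correction terms move a black strand of $N$ to the left of $\bar\ba$, so they vanish. The generators of
$X'/X_2$ are obtained by moving the first new strand across $N$. Those of $X_1/X'$ are obtained by moving the second
new strand across the first one and across $N$. So the map $X'/X_2\to X_1/X'$ induced by $\tau$ is the identity of
$FM\circ FN$.

Let $B$ be the cohomology of $C(X_1/X_2)$. We have an exact sequence and two connecting maps
$$0\to H(FM,FN)\xrightarrow{j}B\xrightarrow{p}H(FM,FN)\to 0,$$
$$H(M,F^2N)\xrightarrow{\iota}B\xrightarrow{\pi}H(F^2M,N).$$
The maps $\iota$ and $\pi$ commute with $\tau$, and we have $\pi\iota=0$, $p\iota=\partial$, $\pi j=\partial$ and
$p\tau j=\id$. Also $p\tau^2j=0$, since $\tau^2$ is a polynomial in the dots. Given $s\in H(M,F^2N)$, we can write
$\iota s=\tau j\partial s-js'$ for some $s'$. Applying $\pi$ gives $\partial s'=\tau\partial^2s$, and applying $p\tau$ gives
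$s'=-\partial\tau s$. This proves (\ref{eq:tau}).

\smallskip
The same argument applies to $H'$, where we take for $\partial$ the inverse of the connecting isomorphism. Let $v$ be the simple
$T^\ba$-module of highest weight. The functors $H(v,-)$ and $H'(v,-)$ are defined on the lowest weight category
of $T^{\bar\ba}$. That category is semisimple with one simple object, on which both functors have dimension $1$. So they are
isomorphic. We obtain isomorphisms
$$H(F^mv,N)\xleftarrow{\ \partial^m\ }H(v,F^mN)\iso H'(v,F^mN)\xrightarrow{\ \partial^m\ }H'(F^mv,N),$$
natural in $N$. By (\ref{eq:tau}) and the naturality of $\partial$, their composition commutes with the dots and crossings of $F^m$. Since
$P^0=\bigoplus_mF^mv$, it follows from (W2) that $G$ and $G'$ are isomorphic on the category of sums of summands of
$P^0$.

\smallskip
Let $\bar v$ be the simple $T^{\bar\ba}$-module of highest weight. We have
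$e_0G(M)=\bigoplus_mH(M,F^m\bar v)\simeq\bigoplus_mH(F^mM,\bar v)$, so the functor $e_0G$ preserves injective maps. Since
$G(M)$ has no non-zero submodule killed by $e_0$, the functor $G$ preserves injective maps between modules with a
standard filtration.

Let $P$ be projective and embed it in a sum $J_0$ of copies of $P^0$. A costandard module $\nabla$ is a quotient of a sum of copies of the injective module
$P^0$, so every map $P\to\nabla$ extends to $J_0$. Hence $\Ext^1(J_0/P,\nabla)=0$. So $J_0/P$ has a
standard filtration and it embeds in a sum $J_1$ of copies of $P^0$. We deduce that
$G(P)=\ker(G(J_0)\to G(J_1))$, and likewise for $G'$. Morphisms between projective modules extend to such injective
presentations. So the isomorphism between $G$ and $G'$ extends to all projective modules.
\end{proof}

\begin{prop}
\label{pr:rotation}
The rotation of $\BR^3$ by $2\pi$ acts as the identity on $\CK$.
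\end{prop}

\begin{proof}
Consider a diagram $D_0^\dagger D_1$ with middle level $\bar\ba$. We denote by $D^\vee$ a diagram $D$ turned by $\pi$ in its
plane. Then $D_2=(D_0^\dagger)^\vee$ is a half-plat, and we put $M_2=\Phi(D_2)$. The counterclockwise half turn of the link is
the composition of planar isotopies
$$D_0^\dagger D_1\rightsquigarrow U_\ba^\dagger(D_2\otimes\bar\ba)D_1\rightsquigarrow
U_\ba^\dagger(\ba\otimes D_1)D_2\rightsquigarrow D_1^\vee D_2.$$
The first one fixes $D_1$, the second one exchanges heights and the third one fixes $D_2$. So this half turn sends $[f]$ to
$\doteq\psi_{M_2}C(1\circ f)\zeta$. Here $\zeta$ is a minimal element of the cohomology of $C(M_2\circ M_0)$ and
$\psi:C(-\circ M_1)\iso\Phi(D_1^\vee)$ is an isomorphism of functors. Similarly, the clockwise half turn sends $[f]$ to
$\doteq\psi'_{M_2}C'(f\circ 1)\zeta'$.

Let $\kappa$ be the isomorphism of Proposition \ref{pr:cyclic}. We have $\kappa\zeta\doteq\zeta'$ by minimality. The functor
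$\Phi(D_1^\vee)$ is isomorphic to $\RHom(M,-)$, where $M$ is the object of a half-plat. So its automorphisms are scalars, and
$\psi'\kappa\doteq\psi$. Since $\kappa$ commutes with $f$, the two half turns induce proportional maps. So the full turn acts by a
scalar, and we conclude by Lemma \ref{le:scalar}.
\end{proof}

\subsection{Spectral parameters}
We use a standard deformation of Webster algebras, cf \cite{We2}. We give each red strand a parameter
$t\in ky$, and we replace $x$ by $x-t$ in the relation for a black strand that crosses it twice. The variable $y$ has the
degree of that dot $x$. We obtain graded $k[y]$-algebras $\tT_y$ and $T_y$, and bimodules $\tB_y$.

The polynomial representations that show the independence of the bases of $\tT$ and $\tB$ deform by the same
substitution. So those bases remain bases over $k[y]$. The algebra $T_y$ is also free over $k[y]$. Indeed,
$e_\bu T_y$ is obtained by appending red letters and by taking cokernels of maps $r_M$ as in (\ref{eq:KK}), and those are maps of free graded
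$k[y]$-modules that are injective modulo $y$. We put $\GB_y=T_y\otimes_{\tT_y}\tB_y$. As in the proof of Lemma
\ref{le:local}, this is a bimodule over the algebras $T_y$, and its reduction modulo $y$ is $\GB$.

\begin{lemma}
\label{le:generic}
Assume that the two crossing strands have parameters $0$ and $t\neq 0$. Then $\GB_y$ is free over $k[y]$. After
inverting $y$, the derived functor of a double crossing is isomorphic to the identity.
\end{lemma}

\begin{proof}
Let $e$ be the sum of the idempotents of the words with no black letter between the two red letters. By the
description of the bases, multiplication by the red crossing is an isomorphism $\tT_ye\iso\tB_ye$. So we have a natural isomorphism
$Me\iso(M\otimes\GB_y)e$. It commutes with the diagrams in which the two red strands run side by side, and these
span $e\tT_ye$.

In particular, $\GB_ye$ has no $y$-torsion. So the torsion submodule $N$ of $\GB_y$ is killed by $e$. Now $N/yN$ is a
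submodule of $\GB$ killed by $e_0$. Since $\GB$ has a standard filtration, we have $N/yN=0$, hence $N=0$.

Consider a non-zero finite-dimensional module over $T_y/(y-1)$, over an algebraically closed field, and a generalized
eigenspace for the dots. The crossing of a black strand of eigenvalue $0$ with the red strand of parameter $t$ is invertible.
So is the crossing of a black strand of non-zero eigenvalue with the red strand of parameter $0$. By Remark
\ref{re:eigen}, we can sort the black strands between the two red ones and push them out. So $e$ does not kill the
module. It follows that, after inverting $y$, the functor $M\mapsto Me$ is an equivalence onto $eT_ye$-modules. The last
statement now follows from the first paragraph.
\end{proof}

\begin{lemma}
\label{le:Ly}
There is $c\in k^\times$ such that $L_a$ deforms to a $T_y^{a\bar a}$-module $L_y$, free over $k[y]$, for the parameters
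$(y,cy)$.
\end{lemma}

\begin{proof}
Let $v$ be the projective $T^a_y$-module that lifts $v_{\xi_0}$. All its words end with the unique $i$ such that
$\langle\lambda_{\bar a},\alpha_i^\vee\rangle=1$. The last dot is an endomorphism of $E_iv$, which is a flat deformation of a simple
module. So it acts by $cy$ for some $c\in k$. On $v/(y-1)$, the first black strand always has eigenvalue $1$. By
Remark \ref{re:eigen}, no strand has eigenvalue $0$, so $c\neq 0$.

We append to the words of $v$ a red letter $\bar a$ with parameter $cy$, and we let all crossings with the new strand act by
zero. The only relation to check is that the last dot equals $cy$. We obtain a module $L_y$ whose reduction is simple and
killed by all $E_i$.
\end{proof}

\subsection{Sweep-around move}
Let $D_0,D_1:\emptyset\to\bb$ be half-plats. Let $\beta$ be the pure braid on $a\bar a\bb$ in which the second strand goes once
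around the strands of $\bb$, all crossings being given by $\GB$. We put $J=\Phi(\beta)$.

\begin{lemma}
\label{le:monodromy}
There are isomorphisms $\chi_j:L\circ M_j\iso J(L\circ M_j)$, unique up to scalars. We have
$\chi_1(1\circ f)\doteq J(1\circ f)\chi_0$ for all $f\in\Ext(M_0,M_1)$.
\end{lemma}

\begin{proof}
The isomorphisms exist by (W5), and they are unique up to scalars because $L\circ M_j$ is the object of a half-plat.

We give the strands $a$ and $\bar a$ the parameters $y$ and $cy$, and those of $\bb$ the parameter $0$. We put
$X_j=L_y\circ M_j$. By Lemma \ref{le:generic}, $J$ deforms to a functor $J_y$, and there is an isomorphism
$\omega:\id\iso J_y$ after inverting $y$. We use the long exact sequences relating $\Ext$-groups over $T_y$ and over $T$, together
with the graded Nakayama lemma.

The space $\Ext(L,L)$ is even, so all its elements lift to $\Ext(L_y,L_y)$. By Lemma \ref{le:inflation}, the map
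$\Ext(X_j,X_l)\to\Ext(L\circ M_j,L\circ M_l)$ is then onto. So $\Ext(X_j,X_l)$ is free over $k[y]$, and the endomorphisms of $X_j$
of cohomological degree $0$ form the ring $k[y]$. Since $\Ext^1(L\circ M_j,L\circ M_j)=0$, the isomorphism $\chi_j$ lifts to an
isomorphism $\chi_j:X_j\iso J_yX_j$.

After inverting $y$, the map $\omega^{-1}\chi_j$ is a homogeneous automorphism of a non-zero bounded complex. So it has
cohomological degree $0$, and it equals $c_jy^{m_j}$ for some $c_j\in k^\times$ and $m_j\in\BZ$. By naturality of $\omega$, we obtain
$$c_0y^{m_0}\,\chi_1(1\circ f)=c_1y^{m_1}\,J_y(1\circ f)\chi_0.$$
If $f\neq 0$, then $\chi_1(1\circ f)$ and $J_y(1\circ f)\chi_0$ are elements of a free $k[y]$-module that are non-zero modulo
$y$. So $m_0=m_1$, and we conclude by reducing modulo $y$.
\end{proof}

Consider a tangle with two ends on an axis, contained in a thin cylinder around that axis. We close it by an arc in a
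half-plane bounded by the axis. The \emph{sweep-around move} \cite[(1.1)]{MWW1} is the isotopy that turns this arc once
around the axis. We reduce it to the case of a split link by detaching an unknot. For Khovanov homology, that reduction is noted in
\cite[Remark 3.6]{ReYa}, in connection with \cite{GuLe}.

\begin{prop}
\label{pr:sweep}
The sweep-around move acts as the identity on $\CK$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the closure of the tangle. The move commutes with cobordisms supported in the cylinder. The tangle is
obtained by a saddle from the split union of the axis and a copy of $\Lambda$. On closures, this saddle induces a surjection
$\CK(O\sqcup\Lambda)\to\CK(\Lambda)$, where $O$ is an unknot, because its composition with the birth of $O$ is an isotopy. So it
is enough to treat $O\sqcup\Lambda$.

In that case, the move turns $O$ rigidly around the axis. Up to full rotations of $O\sqcup\Lambda$ and of $\Lambda$, it is the same as carrying
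$\Lambda$ once around a strand of $O$, with $O$ fixed. Those rotations act trivially by Proposition \ref{pr:rotation}.
Seen from $\Lambda$, the strand forms a coil below $\Lambda$, then the coil rises past $\Lambda$ and it is undone above $\Lambda$.

Write $\Lambda=D_0^\dagger D_1$ and remove the top cap of $O$, which does not move. We are left with the diagram
$D=(a\bar a\otimes D_0^\dagger)(U_a\otimes\bb)D_1$. Put $G=\Phi(a\bar a\otimes D_0^\dagger)$, so that $\Phi(D)=G(L\circ M_1)$. The isotopy
first creates $\beta$ above $(U_a\otimes\bb)D_1$, and then absorbs it into $a\bar a\otimes D_0^\dagger$. So it acts by a multiple of
$\psi\,G(\chi_1)$, where $\psi:GJ\iso G$ is an isomorphism of functors.

Sliding the cup above $D_0^\dagger$ gives an isomorphism of functors $G(L\circ-)\simeq L\otimes\Phi(D_0^\dagger)(-)$. Let
$\zeta:L\to G(L\circ M_0)$ be the minimal morphism that corresponds to $[1]$. When $f$ runs over a basis, the morphisms $G(1\circ f)\zeta$
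decompose $\Phi(D)\simeq L\otimes\CK(\Lambda)$ into a direct sum of shifts of $L$. By Lemma \ref{le:monodromy}, we have
$$\psi\,G(\chi_1)\,G(1\circ f)\,\zeta\doteq G(1\circ f)\,\psi\,G(\chi_0)\,\zeta\doteq G(1\circ f)\,\zeta,$$
where the second step holds because $\psi\,G(\chi_0)\,\zeta$ is minimal. So the isotopy acts by a scalar, and we conclude by Lemma
\ref{le:scalar}.
\end{proof}

\subsection{Skein modules}
Morrison, Walker and Wedrich prove the following result \cite[Theorem 2.1]{MWW2}, abstracted from \cite{MWW1}. Consider a
functor from links in $\BR^3$ and their cobordisms to graded vector spaces. Assume that it is monoidal for disjoint
unions, and that the sweep-around move and the rotation by $2\pi$ act trivially. Then the functor extends to links in
oriented $3$-spheres and to an algebra over the lasagna operad, and it defines skein modules of smooth oriented $4$-manifolds with a link in the boundary.
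The argument is topological and it is not affected by colors. They assume that cobordisms preserve a cohomological degree. This only matters for the sign rule,
so it is enough that our maps be even.

Recall that the skein module of $(W,\Lambda)$ is spanned by colored surfaces in the complement of finitely many $4$-balls in
$W$. The boundary of such a surface consists of $\Lambda$ and of links in the boundaries of the balls, and each of the latter is labeled by a
homology class. The relations are multilinearity and the evaluation of the part of a surface contained in a larger ball. For $W=B^4$, evaluation identifies the skein module with the
homology of $\Lambda$.

Theorem \ref{th:functorial} and Propositions \ref{pr:flip}, \ref{pr:rotation} and \ref{pr:sweep} verify the hypotheses, and we obtain our last result.

\begin{thm}
\label{th:skein}
Over any field, Webster's homology for minuscule colors is functorial for link cobordisms in $S^3\times[0,1]$. It extends
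to an invariant $\CS_\Gg(W;\Lambda)$ of smooth compact oriented $4$-manifolds $W$ with a colored link $\Lambda\subset\partial W$. A
colored oriented surface in $W$ with boundary $\Lambda$ defines an element of $\CS_\Gg(W;\Lambda)$ that depends only on its isotopy
class relative to the boundary. We have $\CS_\Gg(B^4;\Lambda)\simeq\CK(\Lambda)$.
\end{thm}

\begin{thebibliography}{MWW2}

\bibitem[BaLa]{BaLa} J.~Baez and L.~Langford, \emph{Higher-dimensional algebra IV: $2$-tangles}, Adv. Math. {\bf 180} (2003), 705--764.

\bibitem[BN]{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. {\bf 9} (2005), 1443--1499.

\bibitem[BaSe]{BaSe} J.~Batson and C.~Seed, \emph{A link-splitting spectral sequence in Khovanov homology}, Duke Math. J. {\bf 164} (2015), 801--841.

\bibitem[Bl]{Bl} C.~Blanchet, \emph{An oriented model for Khovanov homology}, J. Knot Theory Ramifications {\bf 19} (2010), 291--312.

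\bibitem[BKM]{BKM} J.~Brundan, A.~Kleshchev and P.~McNamara, \emph{Homological properties of finite-type Khovanov--Lauda--Rouquier algebras}, Duke Math. J. {\bf 163} (2014), 1353--1404.

\bibitem[CRS]{CRS} J.~S.~Carter, J.~Rieger and M.~Saito, \emph{A combinatorial description of knotted surfaces and their isotopies}, Adv. Math. {\bf 127} (1997), 1--51.

\bibitem[CaKa]{CaKa} S.~Cautis and J.~Kamnitzer, \emph{Knot homology via derived categories of coherent sheaves IV, coloured links}, Quantum Topol. {\bf 8} (2017), 381--411.

\bibitem[CaLa]{CaLa} S.~Cautis and A.~Lauda, \emph{Implicit structure in $2$-representations of quantum groups}, Selecta Math. {\bf 21} (2015), 201--244.

\bibitem[ChRou]{ChRou} J.~Chuang and R.~Rouquier, \emph{Derived equivalences for symmetric groups and $\Gsl_2$-categorification}, Ann. of Math. {\bf 167} (2008), 245--298.

\bibitem[CMW]{CMW} D.~Clark, S.~Morrison and K.~Walker, \emph{Fixing the functoriality of Khovanov homology}, Geom. Topol. {\bf 13} (2009), 1499--1582.

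\bibitem[CrFr]{CrFr} L.~Crane and I.~Frenkel, \emph{Four-dimensional topological quantum field theory, Hopf categories, and the canonical bases}, J. Math. Phys. {\bf 35} (1994), 5136--5154.

\bibitem[EbRou]{EbRou} M.~Ebert and R.~Rouquier, \emph{Higher tensor product for $\Gsl_2$ and Webster algebras}, arXiv preprint, November 2025.

\bibitem[ETW]{ETW} M.~Ehrig, D.~Tubbenhauer and P.~Wedrich, \emph{Functoriality of colored link homologies}, Proc. Lond. Math. Soc. {\bf 117} (2018), 996--1040.

\bibitem[Ei]{Ei} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. {\bf 260} (1980), 35--64.

\bibitem[GuLe]{GuLe} O.~S.~Gujral and A.~S.~Levine, \emph{Khovanov homology and cobordisms between split links}, J. Topol. {\bf 15} (2022).

\bibitem[Ja]{Ja} M.~Jacobsson, \emph{An invariant of link cobordisms from Khovanov homology}, Algebr. Geom. Topol. {\bf 4} (2004), 1211--1251.

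\bibitem[KaKa]{KaKa} S.-J.~Kang and M.~Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. {\bf 190} (2012), 699--742.

\bibitem[Kh]{Kh} M.~Khovanov, \emph{An invariant of tangle cobordisms}, Trans. Amer. Math. Soc. {\bf 358} (2006), 315--327.

\bibitem[Lee]{Lee} E.~S.~Lee, \emph{An endomorphism of the Khovanov invariant}, Adv. Math. {\bf 197} (2005), 554--586.

\bibitem[MaWe]{MaWe} M.~Mackaay and B.~Webster, \emph{Categorified skew Howe duality and comparison of knot homologies}, Adv. Math. {\bf 330} (2018), 876--945.

\bibitem[McN]{McN} P.~McNamara, \emph{Finite dimensional representations of Khovanov--Lauda--Rouquier algebras I: finite type}, J. Reine Angew. Math. {\bf 707} (2015), 103--124.

\bibitem[MWW1]{MWW1} K.~Morrison, K.~Walker and P.~Wedrich, \emph{Invariants of $4$-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. {\bf 26} (2022), 3367--3420.

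\bibitem[MWW2]{MWW2} K.~Morrison, K.~Walker and P.~Wedrich, \emph{Invariants of surfaces in smooth $4$-manifolds from link homology}, arXiv:2401.06600.

\bibitem[ReYa]{ReYa} Q.~Ren and H.~Yang, \emph{Intrinsic Khovanov homology in $\mathbb{RP}^3$}, arXiv:2510.00109.

\bibitem[Rou]{Rou} R.~Rouquier, \emph{$2$-Kac-Moody algebras}, arXiv:0812.5023.

\bibitem[Sa]{Sa} T.~Sano, \emph{Fixing the functoriality of Khovanov homology: a simple approach}, arXiv:2008.02131.

\bibitem[We]{We} B.~Webster, \emph{Knot invariants and higher representation theory}, Mem. Amer. Math. Soc. {\bf 250} (2017), no.~1191; arXiv:1309.3796.

\bibitem[We2]{We2} B.~Webster, \emph{Unfurling Khovanov--Lauda--Rouquier algebras}, arXiv:1603.06311.

\end{thebibliography}

\end{document}
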